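\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\title{The Alexandrov problem in $\HH^2\times\R$ without periodicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

A connected surface without boundary whose mean curvature is a constant
$H\ge0$ will be called an $H$-surface. This paper is about the classification
of properly embedded $H$-surfaces of $\HH^2\times\R$.

The compact ones are rotational spheres \cite{HsHs}. L.~Mazet,
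M.~M.~Rodr\'\i guez and H.~Rosenberg \cite[Theorem 3.1]{MRR} treated those
which are compact in the quotient $\M$ of $\HH^2\times\R$ by a hyperbolic
translation and a vertical translation. They found four types: equidistant
tori, spheres, vertical unduloids, and bigraphs over the totally geodesic torus.
A.~Menezes \cite{Men} solved the same problem for a parabolic translation.

Two questions are left open in \cite{MRR}. The first one is to find the
properly embedded $H$-surfaces contained in a vertical cylinder. In $\R^3$ this
was done by N.~Korevaar, R.~Kusner and B.~Solomon \cite{KKS}, using reflections
in tilted planes, which $\HH^2\times\R$ does not have. Mazet \cite{Maz} later
answered the question for surfaces of finite topology. The second question is
whether $\M$ contains a compact embedded surface with $H=1/2$. We answer both.

In Section~\ref{sec:alex}, we remove periodicity and compactness from the
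theorem of \cite{MRR}. We only ask that the projection of the surface to
$\HH^2$ accumulates at no more than two ideal points; nothing is assumed about
its topology, curvature or area. If there is no such point, the surface is a
sphere or a vertical unduloid. If there is one, it is a horocylinder. If there
are two, it is equidistant to a vertical plane or a symmetric bigraph over that
plane (Theorem~\ref{thm:main}). This is the counterpart of the theorems of
M.~do~Carmo and H.~B.~Lawson \cite{CaLa} and of G.~Levitt and H.~Rosenberg
\cite{LeRo} in hyperbolic space.

The difficulty is that the first contact in the Alexandrov reflection procedure
may take place at infinite height. We replace this procedure by an integral
inequality for the midpoints of the chords of the enclosed domain
(Proposition~\ref{prop:chords}). The idea of sliding each chord according to the
position of its midpoint comes from F.~Brock's continuous Steiner symmetrization
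\cite{Bro}. Y.~Y.~Li, X.~Yan and Y.~Yao \cite{LYY} used such a variation for
compact hypersurfaces with one chord on each line. Here the number of chords is
arbitrary, and the inequality is local.

The same inequality applies in $\R^3$. In Section~\ref{sec:slab}, we deduce
that every properly embedded $H$-surface in a slab of $\R^3$, with $H>0$, is a
symmetric bigraph (Theorem~\ref{thm:slab}).

Finally, in Section~\ref{sec:exist}, we prove that for every quotient $\M$ and
every $H\in(0,1/2]$, there is a compact embedded bigraph of genus $n$ and mean
curvature $H$ if and only if $n\ge2$ (Theorem~\ref{thm:exist}). These surfaces
resemble the doubly periodic examples of Lawson \cite{Law} in $\R^3$. Their
construction relies on a regularity theorem from the preprint \cite{BeWi} of
C.~Bellettini and N.~Wickramasekera, which is not used elsewhere in the paper.

\section{Preliminaries}

\subsection{Notation}\label{sub:not}

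We write $\pi:\HH^2\times\R\to\HH^2$ for the projection, $t$ for the height, and
$a_+=\max\{a,0\}$. Given a geodesic $\gamma$ of $\HH^2$, the \emph{coordinates
about $\gamma$} are $(s,y,t)$, where $s$ is the signed distance to $\gamma$ and
$y$ is the arc length of the foot point on $\gamma$. The metric is then
\[
ds^2+\cosh^2s\,dy^2+dt^2 .
\]
The surface $\{s=s_0\}$ has mean curvature $\frac12\tanh s_0$ with respect to
$-\partial_s$.

A \emph{half-space} $D$ is the product of an open half-plane of $\HH^2$ by $\R$,
and $R_D$ is the reflection in $\partial D$. We say that $D$ is \emph{good} for
an open set $W$ if
\[
R_D(W\cap D)\subset W .
\]
If $W$ is the interior of its closure, a limit $D$ of good half-spaces is good,
because $R_D(W\cap D)$ is an open subset of $\overline W$.

The complement of a properly embedded $H$-surface $\Sigma$ of $\HH^2\times\R$ or
$\R^3$ has two components, its \emph{sides}. Each is the interior of its
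closure. If $W$ is a side and $X$ is a $C^1$ vector field whose support meets
$\overline W$ in a compact set, then
\begin{equation}\label{eq:var}
\int_\Sigma\Div_\Sigma X=\pm2H\int_W\Div X,
\end{equation}
with the sign $+$ when the mean curvature vector points into $W$. We denote by
$\nu$ the unit normal pointing out of $W$.

$H$-surfaces are real analytic, so two properly embedded ones that share an open
piece are equal. If $Y$ is a Killing field, $\langle\nu,Y\rangle$ solves the
Jacobi equation. So if this function is non-negative near one of its zeros, it
vanishes identically, and $\Sigma$ is invariant by the flow of $Y$.

\subsection{An inequality for chords}\label{sub:chords}

Consider $\R^2\times\R$ with the metric $|dx|^2+\rho(x)^2dy^2$. This is
$\HH^2\times\R$ when $x=(s,t)$ and $\rho=\cosh s$, and it is $\R^3$ when
$\rho=1$. Let $p(x,y)=x$. In this subsection, $\nabla$ and $\Div$ are the
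Euclidean operators of $\R^2$.

The graph $y=u(x)$ has area element $\sqrt{1+\rho^2|\nabla u|^2}\,dx$. We put
\[
Tu=\frac{\rho^2\nabla u}{\sqrt{1+\rho^2|\nabla u|^2}} .
\]
Then $-Tu/\rho$ is the projection of the unit normal that points towards
increasing $y$, and $\Div Tu/(2\rho)$ is the mean curvature with respect to this
normal.

Let $\Sigma$ be a properly embedded surface such that $p|_\Sigma$ is proper. The
ends $y\to+\infty$ of the lines $p^{-1}(x)$ all lie in one side of $\Sigma$; let
$W$ be the other side. If $x$ is a regular value of $p|_\Sigma$, then
$W\cap p^{-1}(x)$ is a finite union of intervals $(a,b)$, the \emph{chords} over
$x$. Their endpoints are locally smooth functions of $x$. To a chord we
associate
\[
m=\frac{a+b}2,\qquad V=Ta+Tb .
\]
The lowest chord may have $a=-\infty$; then $m=-\infty$. All sums below are over
the chords over $x$ with $m>0$.

\begin{proposition}\label{prop:chords}
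If $\Sigma$ has constant mean curvature, then for every
$\phi\in C_c^\infty(\R^2)$,
\[
\int_{\R^2}\phi^2\sum m\,\frac{|V|^2}{\rho^2}\,dx
\le4\int_\Sigma y_+^3\,\rho^2|\nabla\phi|^2 .
\]
\end{proposition}

\begin{proof}
At first we do not assume that the mean curvature is constant, but we assume
that $p|_\Sigma$ is generic in the sense of Whitney. Thus its singularities are
folds and cusps, its critical values form a locally finite union $\Gamma$ of
arcs, and outside a discrete set each point of $\Gamma$ is the image of exactly
one critical point, which is a fold. On $\R^2\setminus\Gamma$, define
\[
J=\sum m^2V .
\]
This field is locally bounded. The function $\Div J$ is integrable on bounded
sets, since $\Div V$ is controlled by the mean curvature and the integral of
$\sum\rho|\nabla m|$ by the area.

We compute the jump of $J$ at the image of a fold point of height $y=c$. Let $e$
be the unit normal to $\Gamma$ pointing to the side over which $\Sigma$ has two
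more sheets $u_1<u_2$. Let $J^+$ be the limit of $J$ from this side and $J^-$
the limit from the other one. As we approach $\Gamma$,
\[
u_1,u_2\to c,\qquad Tu_1\to-\rho e,\qquad Tu_2\to\rho e .
\]
If $(u_1,u_2)$ is a chord, its vector $V$ tends to $0$, so $J^+=J^-$. Otherwise,
a chord $(a,b)$ with midpoint $m$ splits into $(a,u_1)$ and $(u_2,b)$. The
limits of their midpoints satisfy $m'\le m\le m''$. Since $|Ta|,|Tb|\le\rho$,
\begin{align*}
\langle J^+-J^-,e\rangle
={}&\big((m_+)^2-(m'_+)^2\big)\big(\rho-\langle Ta,e\rangle\big)\\
&+\big((m''_+)^2-(m_+)^2\big)\big(\rho+\langle Tb,e\rangle\big)\ \ge\ 0 .
\end{align*}
(When $a=-\infty$ the first term is absent.) We apply the divergence theorem on
the components of $\R^2\setminus\Gamma$. The exceptional points do not
contribute, because $J$ is bounded. We get
\begin{equation}\label{eq:div}
\int_{\R^2\setminus\Gamma}\Div(\phi^2J)
=-\int_\Gamma\phi^2\langle J^+-J^-,e\rangle\le0 .
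\end{equation}

The map $\tau(\xi)=\xi/\sqrt{1+|\xi|^2}$ is $1$-Lipschitz and is the gradient of
a convex function. Hence
$\langle\tau(\xi)-\tau(\xi'),\xi-\xi'\rangle\ge|\tau(\xi)-\tau(\xi')|^2$. For
$\xi=\rho\nabla b$ and $\xi'=-\rho\nabla a$, this reads
$2\langle V,\nabla m\rangle\ge|V|^2/\rho^2$. Moreover, for $m>0$,
\[
2|\phi||\nabla\phi|\,m^2|V|
\le\frac12\phi^2m\frac{|V|^2}{\rho^2}+2\rho^2m^3|\nabla\phi|^2 .
\]
We insert these two inequalities in \eqref{eq:div}. We then use that $m\le b$,
and that $dx$ is at most the area element of the graph of $b$. This gives
\begin{equation}\label{eq:generic}
\int_{\R^2}\phi^2\sum m\frac{|V|^2}{\rho^2}
\le4\int_\Sigma y_+^3\rho^2|\nabla\phi|^2+4\omega\int_\Sigma y_+^2\rho\,\phi^2 .
\end{equation}
Here $\omega$ is the oscillation, over the support of $\phi$, of the mean
curvature with respect to $\nu$, so that $|\Div V|\le2\rho\omega$.

Now let $\Sigma$ have constant mean curvature. By Whitney's theorem
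\cite[Chapter VI]{GoGu}, generic maps $\Sigma\to\R^2$ are dense in the fine
$C^\infty$ topology, in which proper embeddings form an open set. So there are
generic maps $p_k$, with $|p_k-p|\le1$ and converging smoothly to $p|_\Sigma$ on
compact sets, such that the maps $(p_k,y)$ are proper embeddings. We apply
\eqref{eq:generic} to their images, for which $\omega\to0$. Over a regular value
of $p|_\Sigma$, the chords and their vectors $V$ converge to those of $\Sigma$.
Sard's theorem and Fatou's lemma finish the proof.
\end{proof}

\begin{corollary}\label{cor:chords}
Let $\Sigma$ be an $H$-surface of $\HH^2\times\R$ or $\R^3$ as above. Assume
there are $\phi_k\in C_c^\infty(\R^2)$, converging pointwise to $1$, with
$\int_\Sigma y_+^3\rho^2|\nabla\phi_k|^2\to0$. If a chord has midpoint $m>0$,
then $\Sigma$ is symmetric with respect to the plane $\{y=m\}$. If there is no
such chord, then $\{y>0\}$ is good for $W$.
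\end{corollary}

\begin{proof}
By Proposition~\ref{prop:chords} and continuity, $V=0$ for all the chords with
$m>0$. Since $\tau$ is injective, their midpoints are locally constant. So the
reflection in $\{y=m\}$ sends an open piece of $\Sigma$ into $\Sigma$, and
therefore preserves $\Sigma$.

If all chords have $m\le0$, then $(x,y)\in W$ and $y>0$ imply $(x,-y)\in W$
whenever $x$ is a regular value. By density, the reflection of $W\cap\{y>0\}$ is
an open subset of $\overline W$, hence of $W$.
\end{proof}

\section{The Alexandrov problem for surfaces with at most two ideal points}
\label{sec:alex}

For $\Sigma\subset\HH^2\times\R$, let $\Lambda$ be the set of points of
$\partial_\infty\HH^2$ at which $\pi(\Sigma)$ accumulates. It is empty exactly
when $\Sigma$ lies in a vertical cylinder.

\begin{theorem}\label{thm:main}
Let $\Sigma$ be a properly embedded $H$-surface of $\HH^2\times\R$.
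\begin{enumerate}
\item If $\Lambda$ is empty, then $H>1/2$ and $\Sigma$ is a rotational sphere or
a vertical unduloid (possibly a cylinder).
\item If $\Lambda$ is one point, then $H=1/2$ and $\Sigma$ is the product of a
horocycle by $\R$.
\item If $\Lambda$ consists of the endpoints of a geodesic $\gamma_0$, then, in
coordinates about $\gamma_0$, either
\begin{enumerate}
\item $\Sigma=\{s=s_0\}$ for some $s_0$; or
\item $H>0$, $\Sigma$ is symmetric with respect to $\{s=0\}$, and
$\Sigma\cap\{s>0\}$ is the graph $s=f(y,t)$ of a smooth function on an open set
of this plane. Moreover, $|\partial_yf|\le\coth f$ and $\tanh f\le2H$.
\end{enumerate}
\end{enumerate}
\end{theorem}

The first item is the theorem of \cite{Maz} without the hypothesis of finite
topology. A surface at bounded distance from a vertical plane falls under the
first or the third item. Applied to a component of the lift of a compact surface
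of $\M$, this gives \cite[Theorem 3.1]{MRR}. A surface inside a horocylinder
falls under the first two items, which gives the embedded case of \cite{Men}.
For $H=1/2$, see also the half-space theorem in \cite{HRS}.

The families of planes that we use are those of \cite{MRR,Men}. We begin by
showing that one can reflect in them without any compactness.

\subsection{Reflection in vertical planes}

Assume that $\Lambda$ is finite, and let $I$ be a component of
$\partial_\infty\HH^2\setminus\Lambda$. Each point of $I$ has a neighborhood $O$
such that $(O\cap\HH^2)\times\R$ lies in one side of $\Sigma$. This side does
not depend on the point, and we denote by $W_I$ the other one. We say that a
half-space $D$ \emph{faces} $I$ if the closed ideal arc of $\pi(D)$ is contained
in $I$. In that case $\pi(\overline{W_I}\cap\overline D)$ is bounded.

\begin{proposition}\label{prop:refl}
Let $D$ face $I$, and let $\gamma$ be a geodesic orthogonal to $\partial\pi(D)$
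with no endpoint in $\Lambda$.
\begin{enumerate}
\item If $D$ meets $W_I$, then $H>0$ and the mean curvature vector points into
$W_I$.
\item Either $D$ is good for $W_I$, or $\Lambda$ is empty and $\Sigma$ is
symmetric with respect to a vertical plane orthogonal to $\gamma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take coordinates about $\gamma$ with $D=\{y>0\}$. Since the endpoints of
$\gamma$ are not in $\Lambda$, the map $p=(s,t)$ is proper on $\Sigma$. The side
$W$ of Subsection~\ref{sub:chords} is $W_I$.

Fix $\eta>0$ such that $\{y>-\eta\}$ still faces $I$, and let
$\delta=\frac14\sinh\eta$. The function $w=\cosh s\,\sinh(y+\eta)$ is the
hyperbolic sine of the signed distance to $\{y=-\eta\}$. So its Hessian is $w$
times the metric of $\HH^2$. For $t_0\in\R$, put
\[
F=w-2\delta-\frac\delta2(t-t_0)^2,\qquad X=F_+^2\,\nabla F .
\]
Where $F>0$, the trace of the Hessian of $F$ on any tangent $2$-plane is at
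least $w-\delta\ge\delta$. Therefore $\Div_\Sigma X\ge\delta F_+^2$ and
$\Div X\ge0$. The set $\overline W\cap\{F\ge0\}$ lies in
$K\times[t_0-C,t_0+C]$, where the compact set $K\subset\HH^2$ and the constant
$C$ do not depend on $t_0$. Besides, $F\ge\delta$ on $D\cap\{|t-t_0|\le1\}$. So
\eqref{eq:var} gives
\[
\delta^3\,\mathrm{Area}\big(\Sigma\cap D\cap\{|t-t_0|\le1\}\big)
\le\pm2H\int_W\Div X\le C',
\]
with $C'$ independent of $t_0$. (For linear area growth inside a cylinder,
compare \cite{KKS,Maz}.) If $D$ meets $W$, it meets $\Sigma$, so the left-hand
side is positive for some $t_0$. This proves the first item.

Let $\beta:\R\to[0,1]$ be smooth, equal to $1$ on $[-1,1]$ and to $0$ outside
$[-2,2]$. Take $\phi_k=\beta(s/k)\beta(t/k)$. On $\Sigma\cap D$, the functions
$s$ and $y$ are bounded. So the area bound gives
$\int_\Sigma y_+^3\rho^2|\nabla\phi_k|^2=O(1/k)$, and Corollary~\ref{cor:chords}
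applies. If $\Sigma$ is symmetric with respect to $\{y=m\}$ with $m>0$, it is
the union of $\Sigma\cap\{y\ge m\}$ and its mirror image. Both have bounded
projection, so $\Lambda$ is empty.
\end{proof}

A geodesic $\gamma$ as in the statement always exists. So, when $\Lambda$ is
finite and not empty, every half-space facing $I$ is good for $W_I$.

\begin{claim}\label{cl:graph}
Take coordinates about $\gamma_0$. Let $W$ be an open set for which all the
half-spaces contained in $\{s>0\}$ or in $\{s<0\}$ are good. Then
$W=\{|s|<f(y,t)\}$ for some $f:\R^2\to[0,\infty]$, and
\begin{equation}\label{eq:lip}
\cosh f(y,t)\le e^{|y-y'|}\cosh f(y',t).
\end{equation}
If moreover $W$ is bounded by an $H$-surface whose projection accumulates at no
ideal point other than the endpoints of $\gamma_0$, then
$\langle\nu,\partial_s\rangle>0$ wherever $s>0$.
\end{claim}

\begin{proof}
Let $(s,y,t)\in W$ with $s>0$, and let $(s',y')\ne(s,y)$ satisfy
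$e^{|y-y'|}\cosh s'\le\cosh s$. The hyperbolic cosine of the distance from
$(s,y)$ to a point $(\bar s,\bar y)$ is
\[
\cosh s\cosh\bar s\cosh(y-\bar y)-\sinh s\sinh\bar s .
\]
When $\bar s\le0$, this does not increase if we replace $(s,y)$ by $(s',y')$. So
the half-plane of points closer to $(s,y)$ than to $(s',y')$ lies in $\{s>0\}$.
Hence $(s',y',t)\in W$. The case $s<0$ is the same, and the first assertion
follows.

Let $q\in\partial W$ with $s(q)>0$. Let $Y$ be the Killing field of the
translations along the geodesic through $\pi(q)$ orthogonal to $\gamma_0$, with
$Y(q)=\partial_s$. The vertical planes orthogonal to $Y$ foliate $\{s>0\}$ and
bound good half-spaces. So a point of $W$ that follows $-Y$ stays in $W$ as long
as $s>0$. Therefore $\langle\nu,Y\rangle\ge0$ on $\partial W\cap\{s>0\}$. If
equality held at $q$, the surface would contain the orbit of $q$, whose
endpoints are not those of $\gamma_0$.
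\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\emph{No ideal point.} Here $I$ is the whole ideal circle and $\pi(W_I)$ is
bounded. A half-space that contains $W_I$ is not good. So, by
Proposition~\ref{prop:refl}, every geodesic is orthogonal to a vertical plane of
symmetry of $\Sigma$. These planes all contain $\{o\}\times\R$, where $o$ is the
center of the smallest closed disk containing $\pi(\Sigma)$. Using the geodesics
through $o$, we see that every plane containing $\{o\}\times\R$ is a plane of
symmetry. So $\Sigma$ is rotational. The embedded rotational $H$-surfaces with
bounded projection are the spheres, cylinders and unduloids, and they have
$H>1/2$ (see \cite{HsHs} and \cite[Section 3]{Maz}).

\medskip

\emph{One ideal point.} We use the half-plane model $\{x_2>0\}$ with
$\Lambda=\{\infty\}$, and we write $W=W_I$. The half-spaces over the half-disks
centered on $\{x_2=0\}$ are good. So are their limits $\{x_1>c\}$ and
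$\{x_1<c\}$. Hence $W$ is symmetric with respect to every plane $\{x_1=c\}$, and
it is invariant by the translations in $x_1$. Reflection in the half-circles
centered at $(x_1,0)$ also shows that a point of $W$ stays in $W$ when $x_2$
increases.

Put $r=\log x_2$. Then $\Sigma$ is generated by a complete curve of the
$(r,t)$-plane, on which $r$ is bounded from below. We write its unit tangent as
$(\sin\alpha,\cos\alpha)$, in such a way that $(\cos\alpha,-\sin\alpha)$ points
into $W$. We have just seen that $\cos\alpha\ge0$. The mean curvature equation
is $\alpha'+\cos\alpha=2H$. Differentiating it, we get $\alpha''=r'\alpha'$, so
$\alpha'=ce^r$ for a constant $c$. If $c\neq0$, then $|\alpha'|$ is bounded away
from zero, which contradicts $\cos\alpha\ge0$. So the curve is a straight line.
Since $r$ is bounded from below on it, $r$ is constant.

\medskip

\emph{Two ideal points.} Let $I_\pm$ be the open ideal arc of $\{\pm s>0\}$, and
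let $W_\pm=W_{I_\pm}$. If $W_+$ meets $\{s>0\}$, then $H>0$ and the mean
curvature vector points into $W_+$, by Proposition~\ref{prop:refl}. Let us prove
that, in this case,
\begin{equation}\label{eq:width}
\tanh s\le2H\quad\text{on }W_+ .
\end{equation}
Let $D$ face $I_+$ and meet $W_+$. Let $d$ be the signed distance to
$\partial D$, positive in $D$, and let $d_0=\sup_{W_+}d$, which is finite. For
small $\eps>0$, the function $d-\eps\sqrt{1+t^2}$ attains its maximum on
$\overline{W_+}$. It does so at a point $q_\eps\in\Sigma$, and
$d(q_\eps)\to d_0$ as $\eps\to0$. Comparing $\Sigma$ with the level surface
through $q_\eps$, we get $2H\ge\tanh d(q_\eps)-O(\eps)$. So $\tanh d_0\le2H$.
Letting $D$ tend to $\{s>0\}$ gives \eqref{eq:width}.

Assume $W_+=W_-$. Every half-space contained in $\{\pm s>0\}$ is a limit of
half-spaces facing $I_\pm$, so it is good for this side. Thus
Claim~\ref{cl:graph} applies, and $f$ is finite by the definition of $W_+$.
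Along $\Sigma\cap\{s>0\}$, the field $\partial_s$ is transverse and points
outwards. So this part of $\Sigma$ is the graph of $f$ over $\{f>0\}$, and $f$
is smooth there. With \eqref{eq:lip} and \eqref{eq:width}, we obtain (b).

Assume $W_+\ne W_-$. If $W_+\subset\{s\le0\}$ and $W_-\subset\{s\ge0\}$, then
$\Sigma=\{s=0\}$. Otherwise we may suppose that $W_+$ meets $\{s>0\}$. The mean
curvature vector then points out of $W_-$. By Proposition~\ref{prop:refl},
$s_0=\inf_{W_-}s\ge0$. The function $\sqrt{1+y^2+t^2}$ has bounded gradient and
Hessian. So, for small $\eps$, the function $s+\eps\sqrt{1+y^2+t^2}$ attains its
minimum on $\overline{W_-}$ at a point $q_\eps\in\Sigma$, and
$s(q_\eps)\to s_0$. The corresponding open sublevel set lies in $W_+$, so
$2H\le\tanh s(q_\eps)+O(\eps)$. Hence $2H\le\tanh s_0$. Together with
\eqref{eq:width}, this gives $\Sigma=\{s=s_0\}$. \qed

\section{Surfaces in a slab of $\R^3$}\label{sec:slab}

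A.~Ros and H.~Rosenberg \cite{RoRo} studied the properly embedded $H$-surfaces
of a slab of $\R^3$ that are symmetric with respect to a plane parallel to the
slab. We show that such a plane always exists.

\begin{theorem}\label{thm:slab}
Let $\Sigma\subset\R^3$ be a properly embedded $H$-surface, $H>0$, lying between
two horizontal planes. Then $\Sigma$ is symmetric with respect to a horizontal
plane, and the part of $\Sigma$ above this plane is a graph.
\end{theorem}

\begin{proof}
We can assume $\Sigma\subset\{|x_3|\le1\}$. Let $W$ be the side into which the
mean curvature vector points. It contains no ball of radius larger than $1/H$,
as one sees by moving such a ball until it touches $\Sigma$. So $W$ lies in the
slab. Put $r=\sqrt{x_1^2+x_2^2}$, and let $\nabla^\Sigma$ be the gradient on
$\Sigma$. Define
\[
A(R)=\mathrm{Area}(\Sigma\cap\{r\le R\}),\qquad
B(R)=\int_{\Sigma\cap\{r\le R\}}|\nabla^\Sigma x_3|^2 .
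\]
We claim that $A(R)\le CR^2\log R$ for large $R$, where $C$ denotes constants
that depend on $\Sigma$. To see this, we apply \eqref{eq:var} to three vector
fields. The cut-off function $\beta$ is the same as above.

First, let $F=x_3^2+\log(R/r)$, a function used for minimal surfaces in
\cite{CKMR}, and let $X=(1-\beta(r))F_+^2\nabla F$. The horizontal part of $\nu$
has length $|\nabla^\Sigma x_3|$, and $\log r$ is harmonic. So the trace of the
Hessian of $F$ on $T\Sigma$ is at least $(2-r^{-2})|\nabla^\Sigma x_3|^2$. For
$r\ge2$ this gives
\[
\Div_\Sigma X\ge2F_+|\nabla^\Sigma F|^2+F_+^2|\nabla^\Sigma x_3|^2 .
\]
We have $|\nabla^\Sigma r|^2+|\nabla^\Sigma x_3|^2\ge1$. So, for
$2\le r\le R/e$, where $F\ge1$,
\[
r^{-2}\le2|\nabla^\Sigma F|^2+9|\nabla^\Sigma x_3|^2\le9\Div_\Sigma X .
\]
The integral of $\Div_\Sigma X$ over $\Sigma\cap\{r\le2\}$ is $O(\log^2R)$, and
the integral of $\Div X$ over $W$ is $O(R^2\log^2R)$. Hence $A(R)\le CR^5$.

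Next, let $X=\beta(r/R)^2x_3\,\partial_{x_3}$. On its support,
$\Div_\Sigma X\ge\frac12\beta(r/R)^2|\nabla^\Sigma x_3|^2-CR^{-2}$. Therefore
\[
B(R)\le CR^2+CR^{-2}A(2R).
\]

Finally, the function $\frac14\beta(r/2)-\beta(r)$ has integral zero on $\R^2$.
So it is the divergence of a radial horizontal field $X_1$, independent of $x_3$
and supported in $\{r\le4\}$. For $X(x)=R^{-1}X_1(x/R)$, we have
$|\Div X-\Div_\Sigma X|\le CR^{-2}|\nabla^\Sigma x_3|^2$. If we put
$\Theta(R)=R^{-2}\int_\Sigma\beta(r/R)$, we get
\[
\Theta(2R)-\Theta(R)=\int_\Sigma\Div X\le C+CR^{-2}B(4R)\le C+CR^{-4}A(8R).
\]
We sum this over dyadic radii, and use $A(R)\le R^2\Theta(R)$. The bound
$A(R)\le CR^5$ improves to $A(R)\le CR^3$. A second summation gives
$A(R)\le CR^2\log R$, as claimed.

Now take $\phi_k=\beta\big(k^{-1}\log\log(r+e)\big)$. Summing over dyadic
annuli,
\[
\int_\Sigma|\nabla\phi_k|^2\le\frac C{k^2}\sum_{1\le j\le2e^{2k}}\frac1j
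\le\frac Ck .
\]
We apply Corollary~\ref{cor:chords} with $y=x_3+2$. The midpoint of every chord
lies on a horizontal plane of symmetry. A surface in a slab has at most one such
plane, so there is at most one chord over each regular value. By Sard's theorem,
$\langle\nu,\partial_{x_3}\rangle\ge0$ above this plane. The inequality is
strict because $\Sigma$ contains no vertical line. Hence each vertical line
meets this part of $\Sigma$ at most once, and transversally.
\end{proof}

\section{Doubly periodic surfaces with $0<H\le1/2$}\label{sec:exist}

We use coordinates about $\gamma_0$. Given $\ell,h>0$, let $G\simeq\Z^2$ be
generated by $y\mapsto y+\ell$ and $t\mapsto t+h$. The quotient is
$\M=\R\times\T$, where $\T$ is the torus obtained from the rectangle
$Q=[-\ell/2,\ell/2]\times[-h/2,h/2]$. We write $\T(s)=\{s\}\times\T$.

\begin{theorem}\label{thm:exist}
Let $\ell,h>0$ and $0<H\le1/2$. There is a compact embedded $H$-surface of genus
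$n$ in $\M$, different from the tori $\T(s)$, if and only if $n\ge2$.
\end{theorem}

By Theorem~\ref{thm:main}, such a surface is a bigraph. The bigraphs mentioned
in \cite{MRR}, and the horizontal unduloids of J.~M.~Manzano and F.~Torralbo
\cite{MaTo}, are tori with $H>1/2$. We do not know whether our genus two surface
is unique up to translation.

\subsection{The restriction on the genus}

The next claim is close to the non-existence result of \cite{MaTo} for surfaces
at bounded distance from a horizontal geodesic.

\begin{claim}\label{cl:rank}
If $\Sigma$ is a compact immersed $H$-surface of $\M$ with $H\le1/2$, then the
image of $\pi_1(\Sigma)$ in $G$ has rank two.
\end{claim}

\begin{proof}
Otherwise this image $G'$ lies in a line of the $(y,t)$-plane. The surface lifts
to a compact surface of $(\HH^2\times\R)/G'$. If the line is the $t$-axis, the
lift touches a vertical circular cylinder from inside, so $H>1/2$.

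If the line is $t=ky$, choose $v$ with $v'(s)=\tanh s\,\sqrt{\cosh^2s+k^2}$. The
upward unit normal of the graphs $t=ky+v(s)+c$ has $\partial_s$-component
$-\tanh s$. So they have mean curvature $1/2$ with respect to it. The function
$t-ky-v(s)$ is well defined on the lift. At its minimum, the lift touches the
quotient of one of these graphs from above. This quotient is not compact, so the
maximum principle gives $H>1/2$.
\end{proof}

A compact bigraph is the double of a domain of $\T$ with non-empty boundary. If
its genus is $0$ or $1$, this domain is a disk or an annulus, which
Claim~\ref{cl:rank} excludes. So $n\ge2$ is necessary.

\subsection{An approximate problem}

Put $L=\ell+h+1$ and $U=\{|s|<L+5\}\subset\M$. Let $g(s)$ be a smooth even
function, non-increasing in $|s|$, with $g=2H$ for $|s|\le L$ and $g=H$ for
$|s|\ge L+1$. For a set $E\subset U$ of finite perimeter, let
\[
\cA(E)=\mathrm{Per}(E;U)-\int_Eg .
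\]
We look for a critical point of $\cA$ inside $\{|s|<L\}$. We have $g\le1$ and
$\Div(\tanh s\,\partial_s)=1$. So, if $E$ is relatively compact in $U$,
\begin{equation}\label{eq:calib}
\cA(E)\ge\int_{\partial E}\big(1-\tanh s\,\langle\nu,\partial_s\rangle\big)
\ge\int_{\partial E}\frac{|\langle\nu,\partial_t\rangle|}{\cosh s}\ge0 .
\end{equation}
The function $\tanh s-g(s)$ is strictly increasing for $s\ge0$, and it vanishes
at some $s_*\in(0,L+1)$. We put $E_*=\{|s|<s_*\}$ and $c_*=\cA(E_*)>0$.

Let $\Phi$ be a smooth even function, equal to $(1-u^2)^2/4$ on $[-2,2]$, with
$2\le\Phi''\le C$ outside $[-1,1]$. Let
$\sigma=\int_{-1}^1\sqrt{\Phi/2}=\sqrt2/3$. For $u\in-1+H_0^1(U)$, define
\[
\mu_\eps(u)=\frac1{2\sigma}\Big(\frac\eps2|\nabla u|^2+\frac{\Phi(u)}\eps\Big)
d\mathrm{vol},\qquad
\cF_\eps(u)=\int_Ud\mu_\eps(u)-\int_Ug\,\frac{u+1}2 .
\]
The critical points of $\cF_\eps$ solve the Allen--Cahn equation
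\begin{equation}\label{eq:AC}
-\eps\Delta u+\Phi'(u)/\eps=\sigma g .
\end{equation}
We will use the three-dimensional case of \cite[Theorem 1.2]{BeWi}.

\begin{theorem}[Bellettini--Wickramasekera]\label{thm:BW}
Let $g$ be smooth and positive on a Riemannian $3$-manifold, not necessarily
complete. Let $u_j$ be uniformly bounded solutions of \eqref{eq:AC}, with
$\eps_j\to0$ and uniformly bounded Morse index. Assume that $\mu_{\eps_j}(u_j)$
converges to a Radon measure $\mu\ne0$, and that $(u_j+1)/2\to\mathbf 1_E$ in
$L^1_{\rm loc}$. Then $\mu$ is the sum of the area measures of two surfaces,
possibly empty or disconnected:
\begin{itemize}
\item a properly embedded minimal surface, counted with even multiplicities;
\item a properly immersed surface $\Sigma$ bounding $E$, counted once, with mean
curvature $g/2$ with respect to the normal pointing into $E$.
\end{itemize}
Near a point where it is not embedded, $\Sigma$ is the union of two tangent
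embedded disks, each lying on one side of the other.
\end{theorem}

We call these last points \emph{touching points}. By the maximum principle, the
two disks have opposite normals there, and the region between them is outside
$E$.

We restrict $\cF_\eps$ to the functions that are even in $y$ and in $t$. In
Appendix~\ref{app:level}, we show that this restriction has a mountain pass
level $c_\eps$ with
\begin{equation}\label{eq:level}
c_*<\liminf_{\eps\to0}c_\eps\le\limsup_{\eps\to0}c_\eps<2\ell h .
\end{equation}
The functional is $C^2$ and coercive, and its gradient is a compact perturbation
of a multiple of the identity. So the mountain pass theorem with index bound
\cite[Chapter 10]{Gho} gives a solution $u=u_\eps$ of \eqref{eq:AC}, at level
$c_\eps$, whose index among even functions is at most one. By the maximum
principle, $-1<u\le1+\eps\sigma/2$ in $U$.

\begin{claim}\label{cl:AC}
For small $\eps$, and up to translations by half-periods, $u$ has the following
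properties.
\begin{enumerate}
\item It is non-decreasing in $y$ on $[0,\ell/2]$ and in $t$ on $[0,h/2]$.
\item Its Morse index in $U$ is at most $4$.
\item Its lift satisfies $u\circ R_D\ge u$ on $D\cap\{|s|<L+5\}$, for every
half-space $D$ contained in $\{s>0\}$ or in $\{s<0\}$.
\item $u\le-1+\eps$ for $|s|\ge L+3$, and $\mu_\eps(u)$ has mass $O(\eps)$ on
$\{|s|\ge L+4\}$.
\end{enumerate}
\end{claim}

\begin{proof}
1. Even functions correspond to functions on the box
$U\cap\{0<y<\ell/2,\ 0<t<h/2\}$, with the Neumann condition on its four lateral
faces. For this problem, the second eigenvalue of the linearized operator is
non-negative. The function $v=\partial_yu$ solves the linearized equation. It
vanishes on $\partial U$ and on the faces $y=0,\ell/2$, and it satisfies the
Neumann condition on the other two. Suppose that $v$ changes sign in the box.
The second variation vanishes on the plane spanned by $v_+$ and $(-v)_+$. A
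non-zero element of this plane is orthogonal to the first eigenfunction, so it
is a second eigenfunction. It has zero Dirichlet and Neumann data on the face
$y=0$, which contradicts unique continuation. So $v$ has a sign, which a
translation by $\ell/2$ reverses. The same applies to $\partial_tu$.

2. The second variation splits according to the parities in $y$ and $t$. If
$\partial_yu\not\equiv0$, it is a positive solution of the linearized equation
on $\{0<y<\ell/2\}$. Then the second variation is non-negative on the functions
that are odd in $y$. If $\partial_yu\equiv0$, we replace sines by cosines in the
Fourier series in $y$. This sends odd functions injectively to even ones, and
preserves the second variation and the parity in $t$. The same holds with $y$
and $t$ exchanged. So each of the four parity classes has index at most one.

3. We use the moving plane method, in the form of \cite{BeNi}, on the lift
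$\widetilde U$ of $U$ to $\HH^2\times(\R/h\Z)$. Fix a geodesic orthogonal to
$\gamma_0$. Let $D_\lambda\subset\{s>0\}$ be bounded by the plane orthogonal to
it at $s=\lambda$, for $0<\lambda<L+5$. The cap $D_\lambda\cap\widetilde U$ is
connected and relatively compact, and $R_{D_\lambda}$ strictly decreases $|s|$
on $D_\lambda$. So $w_\lambda=u\circ R_{D_\lambda}-u$ is defined on the cap.
Since $g\circ R_{D_\lambda}\ge g$, it satisfies
$-\Delta w_\lambda+bw_\lambda\ge0$ with $b$ uniformly bounded. It vanishes on
$\partial D_\lambda$ and is positive on the rest of the boundary of the cap.

The maximum principle for domains of small volume gives $w_\lambda\ge0$ for
$\lambda$ close to $L+5$. If $w_\lambda\ge0$, then $w_\lambda>0$ in the cap. For
nearby parameters, the function is then positive outside a set of small volume,
and hence non-negative everywhere. So $w_\lambda\ge0$ for all $\lambda$. Every
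half-space of $\{s>0\}$ that meets $\widetilde U$ is a limit of half-spaces of
this kind. The case of $\{s<0\}$ is the same.

4. Let $q(r)=\tanh(r/\sqrt2)$ and $\bar u_r=q((r-s)/\eps)+\eps/4$. For
$s\ge L+1\ge2$, where $g\le1/2$, we have
\[
-\eps\Delta\bar u_r+\frac{\Phi'(\bar u_r)}\eps-\sigma g
=\frac12-(1-q^2)\Big(\frac34-\frac{\tanh s}{\sqrt2}\Big)-\sigma g+O(\eps)>0 .
\]
Since $\sigma<1/2$, we have $\bar u_r>u$ on $\{L+1\le s\le L+5\}$ when $r$ is
large. The same inequality holds on the boundary of this region for every
$r\ge L+2$. Decreasing $r$, we get $u\le\bar u_{L+2}$ there. We argue likewise
for $s<0$. So $-1<u\le-1+\eps$ and $\Phi(u)/\eps=O(\eps)$ for $|s|\ge L+3$. Now
multiply \eqref{eq:AC} by $\chi^2(u+1)$, where $\chi=0$ for $|s|\le L+3$ and
$\chi=1$ for $|s|\ge L+4$. Integration by parts gives
$\eps\int\chi^2|\nabla u|^2=O(\eps)$.
\end{proof}

\subsection{The genus two surfaces}

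Take a sequence $\eps\to0$ along which $c_\eps\to c\in(c_*,2\ell h)$,
$\mu_\eps(u_\eps)\to\mu$ and $(u_\eps+1)/2\to\mathbf 1_E$ in $L^1$. By
Claim~\ref{cl:AC}, no mass is lost at $\partial U$, and $\mu$ and $E$ are
supported in a compact subset of $U$. So $\mu(U)-\int_Eg=c>0$, and
Theorem~\ref{thm:BW} applies.

Comparison with the tori $\T(s)$ shows that the only compact minimal surface of
$\M$ is $\T(0)$, whose area is $\ell h$. If $\mu$ had a minimal part, we would
get $c\ge2\ell h+\cA(E)\ge2\ell h$. So there is none, and
\[
c_*<\cA(E)=c<2\ell h .
\]
In particular, the compact surface $\Sigma$ is not empty.

Let $W$ be the open set of points near which $E$ has full measure. Its boundary
is $\Sigma$, and it inherits the monotonicity properties of the $u_\eps$. By
Claims~\ref{cl:AC} and~\ref{cl:graph}, $W=\{|s|<f(y,t)\}$, where $f$ satisfies
\eqref{eq:lip}. On $Q$, the function $f$ is even in each variable, and
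non-decreasing in $|y|$ and in $|t|$.

\begin{claim}
We have $f(0,0)=0$ and $\max f<L$. In particular, $\Sigma$ has constant mean
curvature $H$.
\end{claim}

\begin{proof}
Let $s_1=f(0,0)=\min f$ and $s_2=f(\ell/2,h/2)=\max f$. Suppose $s_1>0$.
Comparison with $\T(s_1)$ and $\T(s_2)$ gives $g(s_1)\le\tanh s_1$ and
$g(s_2)\ge\tanh s_2$. So $s_2\le s_*\le s_1$ and $W=E_*$. This contradicts
$c>c_*$.

When $f(y,0)<|s|<f(y,h/2)$, the vertical circle over $(s,y)$ meets $\Sigma$ at
least twice. So \eqref{eq:calib} gives
\[
2\ell h>4\int_{-\ell/2}^{\ell/2}\big(f(y,h/2)-f(y,0)\big)\,dy .
\]
Hence $f(y,h/2)-f(y,0)<h/2$ for some $y\in[0,\ell/2]$. We now go from $(0,0)$ to
$(\ell/2,h/2)$ through $(y,0)$ and $(y,h/2)$, using \eqref{eq:lip} on the two
horizontal segments. We get $\log\cosh s_2\le(\ell+h)/2$, so $s_2<L$.
\end{proof}

Let $K=\{f=0\}\subset Q$. If $f(\ell/2,0)=0$, then $W$ does not meet $\{t=0\}$.
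Since $\Sigma$ can be pushed into $W$ along its normal, this contradicts
Claim~\ref{cl:rank}. In the same way, $f(0,h/2)>0$. So $K$ is a non-empty
compact subset of the interior of $Q$, and
\begin{equation}\label{eq:rect}
(y,t)\in K\quad\Longrightarrow\quad[-|y|,|y|]\times[-|t|,|t|]\subset K .
\end{equation}

\begin{claim}
$\Sigma$ is embedded.
\end{claim}

\begin{proof}
The second part of the proof of Claim~\ref{cl:graph} applies to each sheet of
$\Sigma$. So $\langle\nu,\partial_s\rangle$ is positive for $s>0$ and negative
for $s<0$, and all the touching points lie on $\T(0)$. On $\T(0)$ we have
$\langle\nu,\partial_s\rangle=0$. Otherwise the $s$-line through the point would
meet $W$, and the point itself would be in $W$. Thus $\Sigma$ meets $\T(0)$
orthogonally, along regular closed curves whose union is $\partial K$.

Let $x\in\partial K$ be a touching point. Near $x$, the set $K$ is the closed
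region between two tangent arcs. So $K$ contains no non-degenerate rectangle
with a corner at $x$. By \eqref{eq:rect}, $x$ lies on a coordinate axis. The
common tangent line is also an axis: if $x\ne0$, because $K$ contains the
segment from $0$ to $x$; and if $x=0$, by symmetry.

Up to renaming the coordinates of $Q$, we can assume that $x=(y_0,0)$ with
$y_0\ge0$, and that the tangent is the $y$-axis. As $x$ is not interior to $K$,
\eqref{eq:rect} gives $K\cap\{y>y_0\}\subset\{t=0\}$. One of our regular closed
curves passes through $x$ and enters $\{y>y_0\}$. Its velocity then vanishes at
the point where $y$ is largest, a contradiction.
\end{proof}

It follows that $K$ is a smooth compact domain. It is star-shaped by
\eqref{eq:rect}, so it is a disk. We have proved the following.

\begin{proposition}\label{prop:genus2}
For all $\ell,h>0$ and $0<H\le1/2$, there is a compact embedded $H$-surface of
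genus two in $\M$. It is a bigraph over the complement of a disk in $\T(0)$, and
it is symmetric with respect to $\{s=0\}$, $\{y=0\}$ and $\{t=0\}$.
\end{proposition}

Given $n\ge2$, we apply Proposition~\ref{prop:genus2} with vertical period
$h/(n-1)$ and lift the surface to $\M$. We obtain the double of a torus minus
$n-1$ disks, which has genus $n$. This completes the proof of
Theorem~\ref{thm:exist}.

\appendix

\section{The mountain pass level}\label{app:level}

Here we define $c_\eps$ and prove \eqref{eq:level}. Let
$q_\eps(r)=q(r/\eps)/q(\eps^{-1/2})$ for $|r|\le\sqrt\eps$, extended
continuously by $\pm1$. Its one-dimensional energy
$\frac1{2\sigma}\int(\frac\eps2(q_\eps')^2+\Phi(q_\eps)/\eps)$ tends to $1$.
Consider the continuous paths of even functions in $-1+H^1_0(U)$ that join
$v_\eps=q_\eps(s_*-|s|)$ to the constant $-1$. We let $c_\eps$ be the infimum,
over these paths, of the maximum of $\cF_\eps$. We have $\cF_\eps(-1)=0$ and
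$\cF_\eps(v_\eps)\to c_*$. So \eqref{eq:level} implies that $c_\eps$ exceeds the
values at both endpoints when $\eps$ is small.

\medskip

\emph{The lower bound.} We first check that $E_*$ is a strict local minimum of
$\cA$ in $L^1$ (see \cite{MoRo} for general results of this type). Let $k(s)$ be
smooth, odd and compactly supported in $(-L-5,L+5)$. We ask that $|k|<1$ except
at $\pm s_*$, and that $k=1-\alpha(s-s_*)^2$ near $s_*$. The function
\[
\psi=\Div(k\partial_s)-g=k'+k\tanh s-g
\]
is even and vanishes at $s_*$. Moreover
$\psi'(s_*)\ge\cosh^{-2}s_*-2\alpha>0$ if $\alpha$ is small. So $\psi$ has the
sign of $|s|-s_*$ on $Z=\{||s|-s_*|\le\eta\}$, for some $\eta\in(0,s_*)$ with
$\eta<1$. Writing $E'=E\,\triangle\,E_*$, the divergence theorem gives
\begin{align*}
\cA(E)-c_*&=\int_{U\cap\partial^*E}\big(1-k\langle\nu,\partial_s\rangle\big)
+\int_E\psi-\int_{E_*}\psi\\
&\ge C^{-1}\,\mathrm{Per}(E';U\setminus Z)+\int_{E'\cap Z}|\psi|
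-C\,|E'\setminus Z| .
\end{align*}
If $|E'|$ is small, the relative isoperimetric inequality in the three
components of $U\setminus Z$ bounds this perimeter from below by a multiple of
$|E'\setminus Z|^{2/3}$. So there is $\delta\in(0,|E_*|)$ such that
$\cA(E)>c_*$ whenever $|E'|=\delta$.

For small $\eps$, every path contains a function $v$ with
$\|(v+1)/2-\mathbf 1_{E_*}\|_{L^1}=\delta$. Take such functions on almost
optimal paths, along a sequence that realizes $\liminf c_\eps$. By the
Modica--Mortola theorem \cite{Mod}, functions with bounded
$\int d\mu_\eps$ subconverge in $L^1$ to some $2\cdot\mathbf 1_E-1$, and
$\mathrm{Per}(E;U)\le\liminf\int d\mu_\eps$. The limit set has
$|E\,\triangle\,E_*|=\delta$. Hence $\liminf c_\eps\ge\cA(E)>c_*$.

\medskip

\emph{The upper bound.} We make the slab $E_*$ thin and then open a hole in it,
in the spirit of the catenoid estimate \cite{KMN}. The function
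$a(r)=\cA(\{|s|<r\})$ has derivative $2\ell h\cosh r\,(\tanh r-g(r))$. So it
decreases on $(0,s_*]$, and $a(d)=2\ell h(1-2Hd)+O(d^2)$ as $d\to0$.

For $(y,t)\in Q$, put
\[
z_{r,\tau}=\min\big\{r-|s|,\ \max\{2|y|/\ell,\,2|t|/h\}-\tau\big\} .
\]
Fix a small $d>0$. We consider the path $q_\eps(z_{r,\tau})$, where $(r,\tau)$
goes linearly from $(s_*,-1)$ to $(d,-1)$, and then to $(d,2)$. It joins
$v_\eps$ to $-1$. Along its first part, $\cF_\eps=a(r)+o(1)\le a(d)+o(1)$,
uniformly as $\eps\to0$.

Along the second part, let $\bar\tau$ be the point of $[0,1]$ closest to $\tau$.
A level set of $z_{d,\tau}$ close to level $0$ has two kinds of faces. Those
contained in tori $\T(s)$ have total area
$2\ell h(1-\bar\tau^2)\cosh d+o(1)$, and $|\nabla z_{d,\tau}|=1$ on them. The
others have area at most $C\bar\tau d+o(1)$, and on them $|\nabla z_{d,\tau}|$
lies between two positive constants. None of these constants depends on $d$.
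Since $a(d)\ge\ell h$, the coarea formula gives
\[
\cF_\eps\le(1-\bar\tau^2)\,a(d)+C\bar\tau d+o(1)\le a(d)+C'd^2+o(1).
\]
For $d$ small enough, $a(d)+C'd^2<2\ell h$. This proves \eqref{eq:level}.

\end{document}
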